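\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathcal{E}}

\title{Short pants decompositions by peeling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adapting the peeling process of random triangulations to deterministic surfaces, we prove that every closed hyperbolic surface of genus $g$ has a pants decomposition whose curves have length $O(\sqrt g\,\log^6 g)$. Earlier upper bounds were linear in $g$, and examples of Buser show that the exponent $1/2$ is optimal. This proves Buser's conjecture on Bers' constant up to a power of the logarithm. Similar bounds hold for surfaces with cusps and for arbitrary triangulations.
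\end{abstract}

\section*{Introduction}

Bers \cite{Ber85} showed that a hyperbolic surface can be cut into pairs of pants along geodesics whose lengths are bounded in terms of the topology alone. The dependence of this bound on the topology has been much studied since, see e.g.\ \cite{BP12,BS10,Bus92,BSe92,GPY11,Par24}. In another field, the peeling process \cite{Ang03} has become a standard way to explore random surfaces. Following Angel \& Ray \cite{AR15}, Curien \cite{Cur16} used it to construct hyperbolic triangulations of the plane out of the evolution of their perimeter. We apply this point of view to a fixed surface and find the growth exponent of Bers' bound.

\paragraph{Bers' constant.}
All surfaces in this paper are oriented. Let $B_{g,s}$ be the infimum of the numbers $L$ such that every complete hyperbolic surface of finite area, with genus $g$ and $s$ cusps, has a pants decomposition by geodesics of length at most $L$. Write $B_g=B_{g,0}$. The best bounds known to us are
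\[
\sqrt{6g}-2\;\le\; B_g\;\le\; 4\pi(g-1).
\]
The lower bound is due to Buser \cite[Chapter 5]{Bus92}. The upper bound is due to Parlier \cite{Par24} and improves the constant in the linear bound of Buser \& Sepp\"al\"a \cite{BSe92}. Buser conjectured that $B_{g,s}=O(\sqrt{g+s})$. This is known for punctured spheres and for hyperelliptic surfaces \cite{BP12}, and for fixed $g$ as $s\to\infty$ \cite{BS10}. To our knowledge it was not known whether $B_g=o(g)$.

\begin{theorem}[Bers' constant]\label{thm:hyp}
There is a universal constant $C$ such that, whenever $\chi=2g-2+s\ge 2$,
\[
B_{g,s}\le C\sqrt{\chi}\,\log^6\chi .
\]
In particular $B_g=g^{1/2+o(1)}$ as $g\to\infty$.
\end{theorem}

Theorem \ref{thm:hyp} settles the exponent in Buser's conjecture. We do not remove the logarithmic factor, so the conjecture in its exact form remains open. Summing over the curves, every closed hyperbolic surface has a pants decomposition of total length $O(g^{3/2}\log^6g)$, in place of $O(g^2)$. Guth, Parlier \& Young \cite{GPY11} proved that random surfaces require total length at least $g^{7/6-\varepsilon}$.

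\paragraph{Triangulations.}
We deduce Theorem \ref{thm:hyp} from a combinatorial estimate that does not depend on the genus. A triangulation is a closed connected surface obtained by gluing triangles along their sides. No bound on the vertex degrees is assumed.

\begin{theorem}[Short pants in triangulations]\label{thm:tri}
There is a universal constant $C$ such that every triangulation of genus at least $2$ with $n$ triangles has a pants decomposition in which each curve is homotopic to a closed path of at most $C\sqrt n\,\log^6n$ edges.
\end{theorem}

For comparison, the construction of Colin de Verdi\`ere, Hubard \& de Mesmay \cite{CHM15} gives curves of length $O(\sqrt{gn})$. This is linear in $n$ when the genus is proportional to the size.

\paragraph{Peeling process.}
Cutting a bordered surface along an arc removes a pair of pants, and either merges two boundary components or splits one. This move underlies the classical upper bounds. It is also the elementary step in the peeling of random surfaces of high genus \cite{BCP19}. The difficulty is to repeat it until nothing is left while keeping every boundary component short.

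We take two ideas from the construction in \cite{Cur16}. The order of the peeling steps is ours to choose, and the boundary evolves on its own, so that one may run the perimeter process first and fit the surface to it afterwards. In \cite{Cur16} the second point comes from the spatial Markov property. A fixed surface has no such property. Our substitute is Proposition \ref{prop:route}: if a surface has small diameter and contains a large expander, then \emph{any} moderately long list of splitting instructions can be carried out in it, and what remains is a surface of the same kind. No randomness is left in the final argument.

Section \ref{sec:peel} treats the perimeter process. Section \ref{sec:geo} shows how to realize it, and cuts any triangulation into pieces where this can be done. The theorems are proved in Section \ref{sec:proofs}.

\section{Peeling a ribbon surface}\label{sec:peel}

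Graphs may have loops and multiple edges. Logarithms are natural and all constants in $O(\cdot)$ are universal.

\subsection{Peeling steps}

A \emph{ribbon surface} is a compact surface $R$ with a finite family of disjoint properly embedded arcs, the \emph{bars}, which cut it into discs, the \emph{cells}. Its graph $G(R)$ has a vertex for each cell and an edge for each bar, so that $R$ is a thickening of $G(R)$. We write $|R|$ for the number of bars. Curves are taken transverse to the bars, and the \emph{length} of a curve is its number of crossings with them. The boundary components of $R$ are its \emph{holes}. The \emph{perimeter} of a hole is the number of bar ends on it. The perimeters sum to $2|R|$.

Let $\beta(R)$ be the least $L$ such that all perimeters are at most $L$ and some finite family of disjoint simple closed curves of length at most $L$ cuts $R$ into spheres with at most three holes. If disjoint closed curves cut $R$ into ribbon surfaces $R_i$, with the bars inherited from $R$, then
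\begin{equation}\label{eq:glue}
\beta(R)\le\max_i\beta(R_i).
\end{equation}

A \emph{slit} is a properly embedded arc whose ends are not bar ends. A \emph{peeling step} consists in cutting $R$ along a bar or along a slit. In the first case the bar disappears, and an edge is deleted from $G(R)$. In the second case the bars are divided at their crossings with the slit. In both cases the result is a ribbon surface.

\begin{lemma}\label{lem:peel}
If $R'$ is obtained from $R$ by a sequence of peeling steps, and all perimeters are at most $L$ at all times, then $\beta(R)\le\max(L,\beta(R'))$. In particular $\beta(R)\le2|R|$.
\end{lemma}

\begin{proof}
Consider one step. Since $R$ is oriented, a thin regular neighborhood of the union of the arc and the holes it touches is a pair of pants. Its complement is a copy of the cut surface, in which curves have the same lengths as in $R$. The first claim follows by induction. For the second, cut the bars one after the other. The sum of the perimeters decreases and only discs remain.
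\end{proof}

\subsection{The perimeter process}\label{sec:formal}

Because $R$ is oriented, the effect of a peeling step on the boundary depends only on the ends $p,q$ of the arc. The boundary is opened at $p$ and $q$ and two segments are inserted. One leads from just before $p$ to just after $q$, and the other from just before $q$ to just after $p$. We may therefore describe a peeling without mentioning the interior of $R$.

Fix $\lambda\ge1$. View $\partial R$ as a union of oriented circles on which each bar end has weight $1$. A \emph{formal peeling} is a sequence of the above surgeries, each of one of two types.
\begin{itemize}
\item \emph{Cutting a bar.} The points $p,q$ are the ends of a bar of $R$ not cut before. Their weights are erased and the two new segments have weight $0$.
\item \emph{A formal slit.} The points $p,q$ are distinct points of the original boundary $\partial R$, which are not bar ends and were not used before. Each new segment has weight $\lambda$.
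\end{itemize}
The formal peeling is \emph{realized} by a family of disjoint slits of $R$ if these join the chosen pairs $p,q$, have length at most $\lambda$, and avoid all the bars that are cut. In that case we may perform the true peeling steps in the same order. At each time the holes correspond to the formal circles, and their perimeters are at most the weights of these circles.

\begin{lemma}[Keeping the holes short]\label{lem:formal}
Let $L\ge6\lambda$.
\begin{enumerate}
\item[(i)] At any stage of a formal peeling, a circle of weight $P>L$ can be split into circles of weight at most $L$ by at most $6P/L$ formal slits, without creating a circle of weight larger than $P$.
\item[(ii)] Suppose that the perimeters of $R$ are at most $L$. Let $B\ge\max(|R|,L/2)$, put
\[
k=2400\,(B/L)^2\log B,
\]
and assume that $k\lambda\le B$. For every set of bars there is a formal peeling which cuts exactly these bars and uses at most $k$ formal slits, such that all circles have weight at most $2L$ throughout and at most $L$ at the end.
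\end{enumerate}
\end{lemma}

\begin{proof}
(i) The weight of a circle is carried by bar ends and inserted segments. Each of them weighs at most $\lambda$ and lies between two arcs of the original boundary. We can thus choose $p,q$ so that both arcs between them have weight within $\lambda$ of $P/2$. The formal slit gives two circles with weights in $[P/2,P/2+2\lambda]$, and $P/2+2\lambda\le5P/6$. Repeat as long as a resulting circle weighs more than $L$. If $j$ slits are used, we end with $j+1$ circles of weight at least $L/2$. Hence $(j+1)L/2\le P+2j\lambda\le P+jL/3$, which gives $j\le6P/L$.

(ii) We proceed in rounds. At the start of a round all circles have weight at most $L$. Gather them into groups of total weight at most $L$, merging two groups whenever possible, so that all groups but one weigh more than $L/2$. Choose two groups, possibly equal, whose union carries both ends of as many as possible of the bars that remain to be cut. Cut all these bars. The circles involved have total weight at most $2L$, so afterwards at most one of them weighs more than $L$. Split it by (i), using at most $12$ formal slits. This ends the round.

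During the first $\lfloor k/12\rfloor$ rounds the total weight is at most $2B+2k\lambda\le4B$. The number of groups is then at most $8B/L+1\le F:=10B/L$. Each of these rounds therefore cuts a proportion at least $F^{-2}$ of the remaining bars. So the process ends after at most $F^2\log B+1\le k/12$ rounds.
\end{proof}

\section{Expansion and routing}\label{sec:geo}

\subsection{Minors of expanders}

For a graph $G$ with $a\ge2$ vertices let
\[
h(G)=\min\big\{e(S,S^c)/|S| : 0<|S|\le a/2\big\},
\]
where $e(S,S')$ counts the edges between $S$ and $S'$. If $G$ is connected with degrees at most $3$, then $2/a\le h(G)\le3$. If moreover $h(G)\ge h>0$, a ball grows by a factor at least $1+h/3$ at each step until it has more than $a/2$ vertices. This takes at most $6h^{-1}\log a$ steps, whence
\begin{equation}\label{eq:diam}
\operatorname{diam}G\le12\,h^{-1}\log a .
\end{equation}
We shall use two classical families of graphs.
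\begin{itemize}
\item \emph{Expanders.} There is $\eta\in(0,1)$ such that for each $m\ge2$ some simple graph $\E_m$ with $m$ vertices and degrees at most $3$ satisfies $h(\E_m)\ge\eta$. Random cubic graphs give this for large even $m$ \cite{Bol88}. For odd $m$ subdivide an edge, and for small $m$ take a path.
\item \emph{Bene\v s networks} \cite{Ben65}, \cite[Section 3.2]{Lei92}. For $N=2^j$ there is a simple graph made of $2j+1$ layers of $N$ vertices, in which edges join consecutive layers and each vertex has two neighbors in each adjacent layer, with the following property. Every bijection from the first layer (the inputs) to the last (the outputs) is realized by vertex-disjoint paths of length $2j$.
\end{itemize}

A \emph{model} in $G$ of a simple graph $W$ is a subgraph consisting of vertex-disjoint trees, one for each vertex of $W$, and of one edge between the two corresponding trees for each edge of $W$. Expanders are known to contain models of all small graphs \cite{KR96}. We need a rooted version with explicit dependence on $h$. Its proof is the greedy argument of Plotkin, Rao \& Smith \cite{PRS94}, in the form due to Krivelevich \& Nenadov that is presented in \cite{Kri19}.

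\begin{lemma}\label{lem:minor}
Let $G$ have $a$ vertices, degrees at most $3$ and $h(G)\ge h>0$. Let $\ell\ge\max(1,\log a)$ and $\rho=100\ell/h$. Let $X$ be a set of vertices of $G$, and $W$ a simple graph with $w$ vertices and degrees at most $4$, such that
\[
|X|+4\rho w\le ha/25 .
\]
Then $G-X$ contains a model of $W$ whose trees have at most $4\rho$ vertices each. If also $|X|\ge24\rho w/h$, the model can be chosen so that each of its trees is joined to $X$ by a path of length at most $2\rho$ whose inner vertices avoid $X$ and the model.
\end{lemma}

\begin{proof}
We maintain a partition of the vertices into $X,M,J,F$. The set $M$ carries a model of an induced subgraph of $W$, with trees of at most $4\rho$ vertices. Initially $M=J=\varnothing$. We repeatedly make the first of the following moves that is available.
\begin{enumerate}
\item If some $S\subset F$ satisfies $0<|S|\le|F|/2$ and $e(S,F\setminus S)\le h|S|/8$, move $S$ to $J$.
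\item If a tree of the model has no neighbor in $F$, move its vertices to $J$.
\item If a vertex $v$ of $W$ has no tree, choose in $F$ a neighbor of each existing tree indexed by a neighbor of $v$ (or any vertex of $F$ if there is no such tree). As the first move is unavailable, $G[F]$ has diameter at most $96\ell/h$ by \eqref{eq:diam}. Join the at most four chosen vertices by a tree of $G[F]$ with at most $4\rho$ vertices, assign it to $v$, and move it to $M$.
\end{enumerate}
The inequality $e(J,F)\le h|J|/8$ is preserved by each move. We claim that $|J|<a/4$ at all times. At the first time this fails we have $a/4\le|J|\le3a/4$, and so
\[
ha/4\le e(J,J^c)\le h|J|/8+3(|X|+|M|)<ha/4,
\]
which is absurd. Since $|X|+|M|\le3a/25$, we always have $|F|>a/2$.

The set $F$ never grows, $J$ never shrinks, and each move changes one of them. So the process stops. At that time the model is complete, each tree has a neighbor in $F$, and $G[F]$ has diameter at most $96\ell/h$.

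Under the extra assumption, a set $S\supset X$ with $|S|\le a/2$ and $S\cap M=\varnothing$ has at least $h|S|-3|M|\ge h|S|/2$ outgoing edges in $G-M$. Hence the ball of radius $12\ell/h$ around $X$ in $G-M$ has more than $a/2$ vertices, and meets $F$. We reach any tree by continuing inside $F$.
\end{proof}

\subsection{Realizing a formal peeling}

Let $m\ge2$ and $D\ge1$. We call a ribbon surface $R$ \emph{$(m,D)$-rich} if $G(R)$ has diameter at most $D$ and contains a model of $\E_m$ whose trees have at most $D$ vertices each.

Fix such a model. It has at most $3mD$ edges. Join each vertex outside it to a neighbor that is closer to the model. The resulting spanning subgraph is the \emph{backbone}, and the bars outside the backbone are called \emph{spare}. A tree of the model, together with the added vertices hanging from it, is a \emph{block}. Blocks are trees of diameter at most $3D$, and contracting them turns the backbone into $\E_m$.

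\begin{proposition}[Routing]\label{prop:route}
There is a constant $C_1\ge1$ such that the following holds. Let $R$ be $(m,D)$-rich, with a fixed backbone. Suppose that $\Lambda\ge C_1\log^2m$ and $m\ge2\Lambda^2$, and put $m'=\lfloor m/\Lambda^2\rfloor$. Take $k\le m/\Lambda$ disjoint pairs of points of $\partial R$, none of them a bar end. Then the pairs can be joined by disjoint slits such that:
\begin{enumerate}
\item[(i)] the slits avoid the spare bars and have lengths between $1$ and $\Lambda D$;
\item[(ii)] cutting along the slits gives an $(m',\Lambda D)$-rich surface, whether or not the spare bars are cut as well;
\item[(iii)] once the slits and the spare bars are cut, one can remove pendant trees from the graph so as to leave an $(m',\Lambda D)$-rich surface with at most $5mD$ bars.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a switchboard in $\E_m$.}
Let $N$ be the least power of two larger than $4m/\Lambda$. Take $N$ vertices, called terminals, and two complete binary trees which both have the terminals as their leaves. Let $Y$ and $Y'$ be these trees without their leaves. Add a Bene\v s network, and join the $i$th terminal to the $i$th input and to the $i$th output. Let $W$ be the disjoint union of this graph and $\E_{m'}$. It has degrees at most $4$ and $w=O(m\log m/\Lambda)$ vertices.

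The $2k$ points lie in cells belonging to at most $2k$ blocks. In a breadth-first spanning tree of $\E_m$, the paths from the corresponding vertices to the root contain $O(k\log m)=O(m/C_1)$ vertices. If $C_1$ is large, we may extend their union to a subtree $X$ of the spanning tree with exactly $\lfloor\eta m/50\rfloor$ vertices. It has diameter $O(\log m)$.

Apply Lemma \ref{lem:minor} to $\E_m$ with $h=\eta$ and $\ell=\log m$. Since $\rho w=O(m/C_1)$, both its assumptions hold when $C_1$ is large. We get a model of $W$ in $\E_m-X$ and a path from $X$ to the tree representing the root of $Y$. Replacing each vertex of $\E_m$ by its tree in $G(R)$ lifts the model of $W$ to the backbone, with trees of $O(D\log m)$ vertices.

\medskip
\emph{Step 2: the slits.}
In $\E_m$, the union of $X$, the connecting path and the model of $Y$ is a tree of diameter $O(\log^2m)$. Replacing its vertices by their blocks gives a tree $\tau$ in the backbone, of diameter $O(D\log^2m)$. The cells of $\tau$, glued along the bars of $\tau$, form a disc $\Delta$. We identify $\Delta$ with a round disc in which these bars are straight chords. A straight segment in $\Delta$ then has length at most $\operatorname{diam}\tau$.

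The circle $\partial\Delta$ carries the $2k$ given points, and also the $N$ bars leading from the model of $Y$ to the trees of the terminals. A bar of the connecting path separates the former from the latter. We may therefore label the points $p_i$ and these bars $t_i$ so that their cyclic order is
\[
p_{2k},\dots,p_2,p_1,\;t_1,t_2,\dots,t_N .
\]
Join $p_i$ to the midpoint of $t_{2i}$ by a chord, for $1\le i\le 2k$. These chords are disjoint and divide $\Delta$ into $2k+1$ convex regions. As $N\ge4k+1$, each region has on its boundary a bar $t_j$ with $j$ odd.

For each prescribed pair $\{p_i,p_j\}$ with $i<j$, match the input attached to the terminal behind $t_{2i}$ with the output attached to the terminal behind $t_{2j}$. Extend this to a bijection and route it in the Bene\v s network. The $k$ paths that we need, extended to their terminals, lift to vertex-disjoint paths in the backbone. They have length $O(D\log^2m)$ and avoid $\tau$. Use them to connect the chords in pairs. We obtain $k$ disjoint slits, which satisfy (i) if $C_1$ is large. They avoid the lifted models of $Y'$ and $\E_{m'}$, and the trees of the terminals behind the odd bars.

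\medskip
\emph{Step 3: the cut surface.}
Cut the slits and the spare bars. The model of $\E_{m'}$ survives, and its trees have at most $\Lambda D$ vertices. To bound the diameter, fix a point $y$ in a cell of the model of $Y'$. From any point there is a path to $y$ in $R$, of length $O(D\log m)$, that crosses no spare bar. Follow it until it first meets a slit. If it does meet one, continue along that side of the slit into one of the convex regions of $\Delta$. Go straight to an odd bar $t_j$ of this region, and then reach $y$ through the terminal and $Y'$. The whole path has length $O(D\log^2m)$. So the diameter is at most $\Lambda D$ if $C_1$ is large. Restoring the spare bars only adds edges to the graph. This proves (ii).

A slit enters the hanging part of a block only to reach one of its own ends. Hence the cells that lie outside the model of $\E_m$ and meet no slit form pendant trees in the graph of the cut surface. Removing them preserves the model of $\E_{m'}$ and does not increase the diameter. The remaining bars come from the model of $\E_m$ or from bars crossed by a slit, and each crossing creates one more bar. Their number is at most $3mD+2k\Lambda D\le5mD$, which proves (iii).
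\end{proof}

\subsection{Cutting a triangulation into rich pieces}

Let $T$ be a triangulation with $n\ge3$ triangles, none of which is glued to itself, and put $\ell=\log n$. A \emph{region} $U$ is a connected surface obtained from some of the triangles by performing some of the gluings of $T$. We write $a(U)$ for its number of triangles and $b(U)$ for its number of boundary edges. Its dual graph $G_U$ is connected with degrees at most $3$, and we put $h(U)=h(G_U)$ when $a(U)\ge 2$.

Divide each triangle of $U$ into three quadrilaterals by joining its center to the midpoints of its sides. Let $O_U$ be the graph of this subdivision. Removing a small disc from each quadrilateral gives a ribbon surface $R_U$ with graph $O_U$, whose bars are dual to the edges of $O_U$. All holes of $R_T$ have perimeter $4$.

\begin{proposition}[Decomposition]\label{prop:dec}
There is a constant $C_2\ge 1$ such that, with $A=C_2n\ell^3$, the surface $R_T$ can be cut along disjoint simple closed curves into connected ribbon surfaces with the following properties. Each curve has two different pieces on its two sides. Each piece $R$ either satisfies $|R|\le\sqrt A$, or is $(m,D)$-rich for some $m\le n$ and $D$ such that
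\[
|R|\le mD\qquad\text{and}\qquad4mD^2\le A .
\]
\end{proposition}

No bound on the lengths of the cutting curves is claimed at this point. The proof alternates two rules. The first is a form of the recursive sparse cuts used in routing, see e.g.\ \cite{Rac02}. The second resembles the construction of shallow light trees \cite{KRY95}.

\begin{proof}
Call a region $U$ \emph{good} if $a(U)\ge2$ and
\begin{equation}\label{eq:good}
b(U)\le8\ell\,h(U)\,a(U).
\end{equation}
The closed surface $T$ is good. We prove the statement for $R_U$, for every good region $U$, by induction on $a(U)$. Write $a,b,h$ for the parameters of $U$ and set
\[
\rho=100\ell/h,\qquad r=\lceil4\rho\rceil,\qquad m=\lfloor ha/(100\rho)\rfloor\le n .
\]
If $m\ge2$, Lemma \ref{lem:minor} with $X=\varnothing$ gives a model of $\E_m$ in $G_U$ with trees of at most $4\rho$ vertices. Let $M$ be the set of its triangles, so that $|M|\le ha/25$. If $m<2$, let $M$ consist of any one triangle. Fix a corner $o$ of a triangle of $M$.

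\medskip
\emph{Step 1: a cutting graph.}
We grow a set $Z$ of edges of $U$, which we also view as a graph. Initially $Z$ consists of the boundary edges of $U$ and the sides of the triangles of $M$. By \eqref{eq:good} and $ha\ge2$, it has at most $10\ell ha$ edges. The \emph{parts} are the regions obtained by cutting $U$ along $Z$. Apply the following rules in any order, as long as one of them applies.
\begin{itemize}
\item[(a)] If a part $V$ with $a(V)\ge2$ is not good, take a set $S$ of at most $a(V)/2$ triangles attaining the minimum in $h(V)$. Add to $Z$ the edges between $S$ and the rest of $V$.
\item[(b)] (Only if $m\ge2$.) Suppose that a component of $Z$ with at least $r$ edges contains a vertex $v$ whose distance to $o$ in $Z$ exceeds $3r$, possibly being infinite. Add to $Z$ a shortest edge path of $U$ from $v$ to $o$.
\end{itemize}
Each application enlarges $Z$, so the process stops. Let $z$ be the final number of edges. We show that each rule contributes at most $z/4$ of them.

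An application of (a) adds
\[
h(V)|S|\le\frac{b(V)}{8\ell}\cdot\frac{|S|}{a(V)}
\]
edges. Charge $|S|/(8\ell a(V))$ to each triangle side on the boundary of $V$. The part containing that triangle afterwards has $a'\le a(V)-|S|$ triangles, so the charge is at most $(8\ell)^{-1}\log(a(V)/a')$. These bounds telescope, and a given side is charged at most $1/8$ in total. At most $2z$ sides are ever charged.

An application of (b) adds at most $\operatorname{diam}G_U+1\le\rho\le r/4$ edges, by \eqref{eq:diam}. Just before it, at least $r$ edges of $Z$ have both ends within distance $r$ of $v$ in $Z$. Charge $1/4$ to each of $r$ such edges. Their ends are at distance more than $2r$ from $o$ in $Z$ before the application, and at most $2r$ ever after. So no edge is charged twice.

We conclude that $z\le10\ell ha+z/2$, that is, $z\le20\ell ha$.

\medskip
\emph{Step 2: the pieces.}
Each final part $V$ with $a(V)\ge2$ is good. It has fewer triangles than $U$, because each triangle of $M$ is a part by itself. Push the boundary components of each such $V$ slightly into $V$, and cut $R_U$ along these curves. Inside $V$ we get a copy of $R_V$, to which the induction hypothesis applies.

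The rest of $R_U$ is a ribbon surface. Its graph $Z^+$ consists of the edges of $Z$, each divided in two, and of the three inner edges of every triangle which is a part by itself. It has at most $4z\le80\ell ha$ edges. Its components are the remaining pieces. Each new curve separates one of them from a piece of some $R_V$.

If $m<2$, then $h^2a=O(\ell)$, so $\ell ha=O(\sqrt{n\ell^3})$ and all these pieces have at most $\sqrt A$ bars when $C_2$ is large.

If $m\ge2$, put $D=16000\,\ell\rho$. Since $m\ge ha/(200\rho)$, we have
\[
mD\ge80\ell ha,\qquad mD^2=O(ha\ell^2\rho)=O(n\ell^3).
\]
Rule (b) no longer applies, so the component of $Z^+$ containing $o$ has diameter at most $12r+4\le D$. The inner edges of the triangles of $M$ carry a subdivision of our model of $\E_m$. This component therefore contains a model of $\E_m$ with trees of at most $16\rho\le D$ vertices, and it is $(m,D)$-rich. Every other component has fewer than $4r\le D$ edges. Taking $C_2$ large gives $4mD^2\le A$, and hence also $D\le\sqrt A$.
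\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

We keep the notation of Proposition \ref{prop:dec} and set
\[
\Lambda=C_1\ell^2,\qquad L=30\Lambda^2\sqrt A=O\big(\sqrt n\,\ell^{11/2}\big).
\]
Our aim is to show, for $n$ larger than a universal constant, that
\begin{equation}\label{eq:main}
\beta(R_T)\le2L .
\end{equation}
The plan is as follows:
\[
R_T\;\xrightarrow{\ \text{Prop.\ \ref{prop:dec}}\ }\;\text{rich pieces}\;\xrightarrow{\ \text{Sec.\ \ref{sec:tri}}\ }\;\text{rich pieces with short holes}\;\xrightarrow{\ \text{Sec.\ \ref{sec:rich}}\ }\;\text{short pants}.
\]

\subsection{Peeling a rich surface}\label{sec:rich}

\begin{proposition}\label{prop:rich}
Let $n$ be large enough. Let $R$ be an $(m,D)$-rich surface whose perimeters are at most $L$, with
\[
m\le n,\qquad mD^2\le A,\qquad|R|\le10\Lambda mD .
\]
Then $\beta(R)\le2L$.
\end{proposition}

\begin{proof}
We use induction on $m$, with $n$ fixed. By Lemma \ref{lem:peel} we may assume that $2|R|>L$. Put $B=10\Lambda mD$ and $\lambda=\Lambda D$. Then
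\[
\frac14<\Big(\frac BL\Big)^2\le\frac{100\Lambda^2mA}{900\Lambda^4A}=\frac m{9\Lambda^2}.
\]
In particular $m\ge2\Lambda^2$, so small values of $m$ are already dealt with. We also have $6\lambda\le6\Lambda\sqrt A\le L$. Since $\log B=O(\ell)$ and $\Lambda\ge\ell^2$, for large $n$ we get
\[
k:=2400(B/L)^2\log B\le m/\Lambda,\qquad k\lambda\le mD\le B .
\]

Fix a backbone. Lemma \ref{lem:formal}(ii) provides a formal peeling which cuts exactly the spare bars and uses at most $m/\Lambda$ formal slits. Proposition \ref{prop:route} realizes it. During the true peeling all perimeters are at most $2L$, and at its end they are at most $L$.

Next cut the bars of the pendant trees in Proposition \ref{prop:route}(iii), starting from the leaves. Each step detaches a disc without bars and decreases a perimeter. Apart from these discs, we are left with an $(m',D')$-rich surface $R'$ with perimeters at most $L$, where $m'=\lfloor m/\Lambda^2\rfloor\ge m/(2\Lambda^2)$ and $D'=\Lambda D$. Moreover
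\[
m'D'^2\le mD^2\le A,\qquad|R'|\le5mD\le10\Lambda m'D' .
\]
By induction $\beta(R')\le2L$, and Lemma \ref{lem:peel} gives $\beta(R)\le2L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tri}}\label{sec:tri}

We first prove \eqref{eq:main}. Cut $R_T$ as in Proposition \ref{prop:dec}. Call a piece $R$ \emph{large} if $2|R|>L$, and call a cutting curve \emph{long} if its length exceeds $L$. A piece that is not large has $\beta(R)\le L$ and is not adjacent to any long curve. A large piece is $(m,D)$-rich, with parameters depending on the piece, and
\[
\frac14<\Big(\frac{|R|}L\Big)^2\le\frac m{900\Lambda^4}.
\]
It follows that
\begin{equation}\label{eq:cap}
m\ge2\Lambda^2\qquad\text{and}\qquad12|R|/L\le24(|R|/L)^2\le m/\Lambda .
\end{equation}

Assign each long curve to the adjacent piece with the smaller value of $D$, breaking ties arbitrarily. In each large piece $R$, apply Lemma \ref{lem:formal}(i) with $\lambda=\Lambda D\le L/6$ to the long curves assigned to it. By \eqref{eq:cap} this takes at most $m/\Lambda$ formal slits in all. Realize them by Proposition \ref{prop:route}, without cutting any spare bar. For each slit, remove from $R$ a thin band around it, and attach this band to the piece on the other side of the curve where the slit ends. This gives a new decomposition of $R_T$ along disjoint closed curves, all of length at most $L$. Since each band crosses a bar, the new pieces are again ribbon surfaces.

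Let $\widetilde R$ be the new piece coming from a large piece $R$. It is obtained from an $(m',\Lambda D)$-rich surface, where $m'=\lfloor m/\Lambda^2\rfloor$, by attaching bands. By the assignment rule, each band has length at most $\Lambda D$. By Lemma \ref{lem:formal}(i) and \eqref{eq:cap}, there are at most $m/\Lambda$ of them. Hence $\widetilde R$ is $(m',D')$-rich with $D'=2\Lambda D$, and
\[
m'D'^2\le4mD^2\le A,\qquad|\widetilde R|\le|R|+2mD\le3mD\le10\Lambda m'D' .
\]
Proposition \ref{prop:rich} gives $\beta(\widetilde R)\le2L$, and \eqref{eq:main} follows from \eqref{eq:glue}. Using Lemma \ref{lem:peel} for bounded $n$, we obtain, in every genus,
\begin{equation}\label{eq:final}
\beta(R_T)=O(\sqrt n\,\log^6n).
\end{equation}

Now let $T$ be as in Theorem \ref{thm:tri}. After a barycentric subdivision, which only affects the constant, no triangle is glued to itself. Fill in the holes of $R_T$. The curves given by \eqref{eq:final} cut $T$ into spheres with at most three holes. A curve of length $j$ is homotopic to a closed path of $j$ edges in $O_T$, and hence to one of $O(j)$ edges in $T$. If a complementary component is a disc or an annulus, erase one of the curves bounding it. All components remain spheres with at most three holes. Repeating this leaves a pants decomposition. \qed

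\subsection{Proof of Theorem \ref{thm:hyp}}

Let $S$ be a hyperbolic surface of genus $g$ with $s$ cusps. Its area is $2\pi\chi$. Around each simple closed geodesic of length at most $1/2$, remove the annulus bounded by the two equidistant curves of length $1$. Around each cusp, remove the neighborhood bounded by the horocycle of length $1$.

We use the standard description of the remaining thick part, see \cite[Chapter 4]{Bus92}. By the collar lemma the removed sets are disjoint. The remainder is compact, the injectivity radius of $S$ is bounded below on it, and its boundary curves have bounded curvature and disjoint collars of definite width. All these bounds are universal. The remainder therefore has a simplicial triangulation with $O(\chi)$ triangles, with edges of length $O(1)$, and with $O(1)$ edges on each boundary curve.

Let $S_0$ be a component of the remainder. Coning off its boundary curves gives a triangulation $T$ with $O(\chi)$ triangles. Fill in all the holes of $R_T$ except one in each cone. The resulting surface is $S_0$ with an annulus attached to each boundary curve, and the curves given by \eqref{eq:final} cut it into spheres with at most three holes.

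Since the cones have bounded size, this surface has a homotopy equivalence to $S_0$, homotopic to a homeomorphism, which sends each edge of $O_T$ to a path of $O(1)$ edges of $S_0$. Transporting the curves by the homeomorphism, we get disjoint simple closed curves in $S_0$, each homotopic to a curve of hyperbolic length $O(\sqrt\chi\log^6\chi)$.

Do this for every component, and add the boundary curves of the components. The resulting family cuts $S$ into spheres with at most three holes or cusps. Erase curves as in Section \ref{sec:tri} until a pants decomposition remains, and replace each curve by its geodesic representative. This proves the upper bound. Combined with Buser's lower bound, it gives $B_g=g^{1/2+o(1)}$. \qed

\section{Comments}

\subsection{Random surfaces}

The following heuristic, which is not used above, explains the square root. When one peels a uniform gluing of $n$ triangles, the unexplored sides remain uniformly paired. As long as a positive fraction of them is left, a hole of perimeter $p$ carries of order $p^2/n$ pairs of sides glued to each other. It can thus be split as soon as $p\gg\sqrt n$. The slits of Proposition \ref{prop:route} supply such splittings on an arbitrary surface.

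The exponent $1/2$ need not be the right one for random surfaces. By \cite{GPY11} and Theorem \ref{thm:hyp}, the longest curve in the best pants decomposition of a Weil--Petersson random surface has length between $g^{1/6-o(1)}$ and $g^{1/2+o(1)}$ with high probability. We do not know the true exponent.

\subsection{Perspectives}

We have not tried to optimize the power of the logarithm, and the proof gives $11/2$. Removing it altogether seems to require a new idea, since a typical slit in an expander already has logarithmic length. Orientability was used in Section \ref{sec:formal}, where the effect of a slit had to depend only on its ends. On a non-orientable surface one would also need to prescribe whether each slit is twisted.

\end{document}
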